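\documentclass[fontsize=10pt,paper=a4]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\setkomafont{sectioning}{\bfseries}
\newtheorem{mainthm}{Theorem}
\renewcommand*\themainthm{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand*\Zz{\mathbb{Z}}
\newcommand*\Rr{\mathbb{R}}
\newcommand*\CP{\mathbb{C}\mathrm{P}}
\newcommand*\wt{\widetilde}
\newcommand*\wh{\widehat}
\newcommand*\Bk{\mathcal{B}}
\newcommand*\Ch{\mathcal{C}}

\begin{document}
\title{Orientation reversal and asphericity\\ of symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A surface bundle with hyperbolic fibre and base is symplectic with either orientation, and it stays so under Luttinger surgery on tori which are Lagrangian for both symplectic forms. Such surgeries can kill the first homology while keeping an orientation-reversing symmetry. We prove that they never kill the fundamental group: the resulting manifold is always aspherical. For $\pi_1$-injective tori, the same holds for all torus surgeries of nonzero multiplicity. In particular, the cohomology $S^2\times S^2$, the cohomology $\CP^2\#\overline{\CP}{}^2$ and the rational homology sphere of Lidman and Piccirillo are aspherical.
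\end{abstract}

\section{Introduction}

A closed, orientable, smooth manifold is \emph{smoothly amphicheiral} if it has an orientation-reversing diffeomorphism, and \emph{smoothly chiral} otherwise. Müllner \cite[Theorem B]{Muellner} decided the question of orientation reversal for simply-connected manifolds of dimension at most 6, except for smooth manifolds of dimension 4. In this case gauge theory gives obstructions beyond the signature, and it is expected to do so whenever it gives any information at all. The conjecture is that the Seiberg--Witten invariants of a simply-connected 4-manifold vanish for at least one orientation \cite{Draghici}. By Taubes's theorem \cite{Taubes}, every simply-connected symplectic 4-manifold with $b^+>1$ would then be smoothly chiral.

There is an evident way to look for a counterexample. Let $\pi\colon X\to B$ be an oriented surface bundle whose fibre $F$ is closed, connected and of genus at least 2. The base $B$ is compact, connected and oriented with $\chi(B)<0$, and it may have boundary. Choose an area form $\sigma$ on $B$ and a closed 2-form $\Omega$ on $X$ which is positive on the fibres. By Thurston's argument \cite{Thurston}, such a form exists, and for large $t$ the forms
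\[
 \omega_\pm=\Omega\pm t\,\pi^*\sigma
\]
are symplectic. They induce opposite orientations. We call a finite union $L$ of disjoint, embedded tori in the interior of $X$ a \emph{bi-Lagrangian link} if it is Lagrangian for both forms. Luttinger surgery on $L$ gives a manifold which is again symplectic with both orientations, and it is smoothly amphicheiral if the surgery data are mirror-symmetric. One can kill $H_1(X)$ in this way, and it remains to ask whether one can kill $\pi_1(X)$. The candidates for an exotic $S^2\times S^2$ by Fintushel, Park and Stern \cite{FPS}, Akhmedov and Park \cite{AP} and Lidman and Piccirillo \cite{LP} are all of this kind.

We show that the construction fails for every bundle and every link.

\begin{mainthm}\label{thm:A}
Every manifold which is obtained from $X$ by Luttinger surgeries on the components of a bi-Lagrangian link is aspherical and has infinite fundamental group.
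\end{mainthm}

A general torus surgery has a \emph{multiplicity}, which is the absolute value of the coefficient of the old meridian in the new one, with respect to the Lagrangian framing. The Luttinger surgeries are those of multiplicity one.

\begin{mainthm}\label{thm:B}
Let $L\subset X$ be a bi-Lagrangian link whose components are $\pi_1$-injective. Let $X'$ be obtained by surgeries of nonzero multiplicity on some components of $L$ and by removing open tubular neighbourhoods of the others. Then $X'$ is aspherical. The cores of the surgeries and the components of $\partial X'$ are $\pi_1$-injective, and $\pi_1(X')$ contains a copy of $\pi_1(F)$.
\end{mainthm}

The closest earlier result is due to Baykur \cite{Baykur}, who recently proved that the manifolds of \cite{FPS} and \cite{AP} are aspherical and ruled out further candidates in the same way. He cuts these manifolds along incompressible hypersurfaces into blocks which come from products of punctured surfaces. For a general link no such decomposition is in sight, since the tori may lie over curves which fill the base and the monodromy is arbitrary. Already for the building block $V$ of Lidman and Piccirillo, which involves only two tori, Wuebben \cite{Wuebben} left open whether the fundamental group is trivial. He showed that triviality would give exotic copies of $S^2\times S^2$ and $\CP^2\#\overline{\CP}{}^2$. We answer this question.

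\begin{mainthm}\label{thm:C}
For every choice of the surgery directions, the manifold $V$ of Lidman and Piccirillo is aspherical and has $\pi_1$-injective boundary. Their cohomology $S^2\times S^2$, their cohomology $\CP^2\#\overline{\CP}{}^2$ and their rational homology 4-sphere $W$ are aspherical. The double of $V$ is a smoothly amphicheiral, aspherical, symplectic manifold with the cohomology ring of $S^2\times S^2$.
\end{mainthm}

The main tool is an inequality for singular surfaces in the exterior of $L$. Unless such a surface $S$ can be compressed towards the boundary, its boundary curves wind at most $-\chi(S)$ times around $L$ in total. A sphere in $X'$ would violate this bound.

We do not settle the conjecture on Seiberg--Witten invariants, nor its consequence for symplectic manifolds. Our results also say nothing about tori which are Lagrangian for only one of the two forms, or about irreducible quotients of the bidisc.

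\subsection*{Outline}

Section~\ref{sec:known} collects earlier results. In Section~\ref{sec:taut}, we move a bi-Lagrangian link into a position in which every lift of a torus is the intersection of two well-behaved hypersurfaces. Section~\ref{sec:complement} describes the complement of the link by means of these hypersurfaces. The inequality is proved in Section~\ref{sec:winding}. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Section~\ref{sec:aspherical}, and Theorem~\ref{thm:C} in Section~\ref{sec:LP}.

\subsection*{Terminology}

We write $N(T)$ for a closed tubular neighbourhood of a torus $T$. A \emph{slope} is a primitive class $s\in H_1(\partial N(T))$. \emph{Surgery} with slope $s$ replaces $N(T)$ by a copy of $T^2\times D^2$ in which $s$ bounds a disc, and $T^2\times\{0\}$ is the \emph{core}. A closed curve is \emph{essential} if it is not null-homotopic. The letter $\pi$ also denotes the bundle projection in covering spaces of $X$.

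\section{Earlier results and examples}\label{sec:known}

The following results concern 4-manifolds which carry a structure for both orientations, and the asphericity of torus surgeries.

\begin{itemize}
\item
Kotschick found simply-connected complex surfaces of signature zero which are smoothly chiral \cite{Kotschick92}. He later proved that a compact complex surface with a complex structure for the opposite orientation is geometrically ruled, has vanishing Chern numbers or is covered by the bidisc \cite{Kotschick97}.

\item
Yasui \cite{Yasui} proved that a closed 4-manifold without 1-handles and with $b^+\not\equiv1$ and $b^-\not\equiv1$ mod~4 is not symplectic with both orientations.

\item
Luttinger surgery preserves the existence of a symplectic form \cite{Luttinger,ADK}. It does produce simply-connected manifolds from models other than surface bundles \cite{FPS}. It need not preserve symplectic asphericity either \cite[Theorem 2]{Baykur}.

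\item
Filling the cusps of a hyperbolic 4-manifold along sufficiently long slopes gives an aspherical manifold by the Gromov--Thurston $2\pi$ theorem; see Ratcliffe and Tschantz \cite{RT}.

\item
Nonpositive curvature alone does not imply a statement like Theorem~\ref{thm:B}. The 3-torus is the 0-surgery on the Borromean rings, and the cores are three disjoint geodesics. Their products with $S^1$ are flat tori in $T^4$. Suitable surgeries of multiplicity one on them, with respect to the flat framing, give the product of $S^1$ and the Poincaré sphere.
\end{itemize}

The count in Section~\ref{sec:winding} is a combinatorial Poincaré--Hopf argument. Its model is the use of index counts for essential laminations in 3-manifolds by Gabai and Oertel \cite{GO}. In our situation there is no lamination, and the work consists in extracting a graph with the right cusps from a system of hypersurfaces which cross each other.

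\section{Straightening bi-Lagrangian links}\label{sec:taut}

In this section, we dispose of the tori which are not $\pi_1$-injective and isotope the remaining ones into a standard position. The vanishing of $\Omega$ on $L$ is used only here.

\subsection{Fibred tori and trivial surgeries}

We call an embedded torus $T\subset X$ \emph{fibred} if it is a circle bundle over $S^1$ and $\pi|_T$ is the bundle projection followed by an immersion $S^1\to B$. This immersion is the \emph{base curve} of $T$. The fibres of $T$ are simple closed curves in the fibres of $X$, and we call them the \emph{circles} of $T$. A fibred torus is $\pi_1$-injective if and only if its circles and its base curve are essential.

The direction which is normal to the circles and tangent to the fibres of $X$ defines the \emph{vertical framing} of $T$. With an orientation of the normal bundle, it identifies $\partial N(T)$ with $T\times S^1$. Projection to $S^1$ gives the \emph{winding number}
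\[
 p\colon H_1(\partial N(T))\to\Zz .
\]
Isotopies through fibred tori preserve the vertical framing.

\begin{lemma}\label{fibred}
Every component $T$ of a bi-Lagrangian link is fibred. Its vertical framing is the Lagrangian framing for both $\omega_+$ and $\omega_-$.
\end{lemma}

\begin{proof}
Both $\Omega$ and $\pi^*\sigma$ vanish on $T$. The second condition says that $\pi|_T$ has rank at most one, and the first excludes rank zero. The components of the fibres of $\pi|_T$ are therefore circles. They form a foliation without holonomy, since $\pi$ is injective on short transversals. Thus $T$ is fibred.

Either symplectic form identifies the normal bundle with $T^*T$. It takes the vertical normal field to a 1-form which is positive on the suitably oriented circles. Such 1-forms make up a convex set which contains a translation-invariant form, and the latter defines the Lagrangian framing.
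\end{proof}

Hence the multiplicity of a slope $s$ is $|p(s)|$. The surgeries of multiplicity one are Luttinger surgeries for $\omega_+$ and for $\omega_-$ alike.

\begin{lemma}\label{trivial}
Suppose that a component $T$ of a link of fibred tori bounds an embedded solid torus $R$ which misses the other components, and that the inward normal of $T$ in $R$ induces the vertical framing. Then a surgery of multiplicity one on $T$ can be omitted without changing the resulting manifold.
\end{lemma}

\begin{proof}
Write the slope as $\mu+\gamma$, where $\mu$ is a meridian and $\gamma\in\ker p$. Let $R_0\cong S^1\times D^2$ be the part of $R$ in the exterior of the link, so that $H_1(\partial R_0)=\ker p$. Choose a loop $g_u$ of rotations of $R_0$ whose orbits on $\partial R_0$ represent $\gamma$. On a bicollar $R_0\times[0,1]$, consider the map $(x,u)\mapsto(g_ux,u)$. It extends by the identity to a diffeomorphism of the exterior. This diffeomorphism or its inverse takes $\mu$ to $\mu+\gamma$, and it fixes the other boundary components.
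\end{proof}

\begin{lemma}\label{smallcircles}
If some component of a bi-Lagrangian link has inessential circles, then Lemma~\ref{trivial} applies to some component.
\end{lemma}

\begin{proof}
An inessential circle bounds a unique disc in its fibre. By Stokes's theorem, the $\Omega$-area of this disc is constant along the torus. Choose a component $T$ for which the area is least. A circle of the link which meets the interior of one of the discs of $T$ would bound a smaller disc. So there is no such circle, and the discs sweep out an embedded solid torus as required.
\end{proof}

\subsection{Walls}

From now on, all circles are essential. Give the interior of $B$ a complete hyperbolic metric without cusps, and let $\wt B$ be its universal cover. Let $\wh X\to\wt B$ be the pullback of the bundle, so that $\wh X\simeq F$. By a \emph{lift} we mean a component $A$ of the preimage of $L$ in $\wh X$. It is an annulus or a torus, and it has a base curve $\alpha_A$ in $\wt B$. Choose also a smooth family of hyperbolic metrics on the fibres of $X$.

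We use two standard tools. The first is the collar theorem \cite[Theorem 4.1.1]{Buser}. A simple closed geodesic of length $l$ has an embedded open collar of half-width $w=\operatorname{arcsinh}(1/\sinh(l/2))$, and disjoint simple closed geodesics have disjoint collars.

The second is the curve shortening flow on a closed hyperbolic surface, a hyperbolic annulus or the hyperbolic plane. By Grayson \cite{Grayson}, an embedded closed curve stays embedded. It shrinks to a point in finite time if it is inessential, and otherwise it converges smoothly to the closed geodesic. Disjoint curves stay disjoint, and numbers of intersection points do not increase \cite{Angenent}. Comparison with equidistant curves and with orthogonal geodesics shows that a curve which lies in a collar and is a graph over its geodesic keeps these two properties.

\begin{prop}\label{walls}
Let $L$ be a bi-Lagrangian link with essential circles.
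\begin{itemize}
\item[\textup{(a)}] Every curve $\alpha_A$ is embedded.
\item[\textup{(b)}] There is a $\pi_1(B)$-equivariant family of hypersurfaces $U_A\subset\wh X$, each of which is a circle bundle over $\wt B$, such that $U_A\cap U_{A'}=\emptyset$ whenever $A\neq A'$ and $\alpha_A\cap\alpha_{A'}\neq\emptyset$.
\item[\textup{(c)}] $L$ is isotopic through fibred tori to the link whose lifts are $U_A\cap\pi^{-1}(\alpha_A)$.
\end{itemize}
\end{prop}

\begin{proof}
For homotopic, oriented closed curves $c,c'$ in $\wh X$, let $a(c,c')$ be the integral of $\Omega$ over a homotopy from $c$ to $c'$. This is well-defined because every map from a torus to $F$ has degree zero, and it is additive. It vanishes on two circles of the same lift. Two disjoint, homotopic, essential simple curves in one fibre bound an annulus, so $a$ does not vanish on them. We choose the sign so that $a(c,c')>0$ if the annulus lies to the left of $c$. It follows that no two circles of one lift lie in the same fibre, which is (a).

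Orient the circles of $A$, and let $c$ be one of them. For $b\in\wt B$, let $\gamma_A(b)$ be the closed geodesic in the fibre over $b$ which is homotopic to $c$, and let $w_A(b)$ be the half-width of its collar. Put
\[
 z_A(b)=a(\gamma_A(b),c).
\]
Let $c_A(b)$ be the equidistant curve at signed distance $\frac2\pi\,w_A(b)\arctan z_A(b)$ to the left of $\gamma_A(b)$. This curve does not depend on $c$ or on its orientation. Define $U_A=\bigcup_b c_A(b)$. The construction is equivariant.

Suppose that $A\neq A'$ have circles $c,c'$ in a common fibre. These circles are disjoint. If they are not parallel, then $\gamma_A(b)$ and $\gamma_{A'}(b)$ have disjoint collars for all $b$. If they are parallel and coherently oriented, then $z_{A'}-z_A$ is the nonzero constant $a(c,c')$. In both cases $U_A$ and $U_{A'}$ are disjoint. This proves (b).

For (c), let every circle of $L$ flow in its fibre. This is an isotopy through fibred tori. By compactness, there is a time at which every circle is a graph over its geodesic inside the collar. Now interpolate linearly between this graph and $c_A(b)$. Two circles in the same collar are ordered in the same way as the corresponding curves $c_A(b)$, because both orders are given by the sign of $a(c,c')$. So the circles remain disjoint.
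\end{proof}

\subsection{Taut links}

Let $\wt X$ be the universal cover of $\wh X$. It is a bundle of planes over $\wt B$. If $L$ consists of $\pi_1$-injective fibred tori, its preimage in $\wt X$ is a locally finite union of planes, which we call \emph{sheets}. A sheet $P$ has a \emph{base line} $\ell_P$ in $\wt B$. We write $N_P$ for the component of the preimage of $N(L)$ which contains $P$.

We call $L$ \emph{taut} if there are a neighbourhood $N(L)$ and a $\pi_1(X)$-equivariant family of hypersurfaces $V_P\subset\wt X$, the \emph{walls}, with the following properties.
\begin{itemize}
\item[(T1)] The base lines are properly embedded. Two different base lines are disjoint or cross once transversely, and no three different ones have a common point. Different sheets may have the same base line.
\item[(T2)] $V_P$ is properly embedded and is a line bundle over $\wt B$, and $P=V_P\cap\pi^{-1}(\ell_P)$.
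\item[(T3)] If $P\neq Q$ and $\ell_P\cap\ell_Q\neq\emptyset$, then $V_P\cup N_P$ is disjoint from $V_Q\cup N_Q$.
\item[(T4)] There is a trivialization $N(L)\cong L\times D^2$, with polar angle $\theta$, in which $\pi^{-1}(\ell_P)\cap N_P$ is given by $\sin\theta=0$ and $V_P\cap N_P$ by $\cos\theta=0$. For a base line $\ell$, the hypersurface $\pi^{-1}(\ell)$ is transverse to $\partial N_P$, and it meets $N_P$ only if $\ell$ meets $\ell_P$.
\end{itemize}
These properties persist if $N(L)$ is made thinner.

\begin{prop}\label{taut}
A bi-Lagrangian link with $\pi_1$-injective components is isotopic through fibred tori to a taut link. Every manifold obtained by Luttinger surgeries on an arbitrary bi-Lagrangian link is also obtained by surgeries of multiplicity one on a taut link.
\end{prop}

\begin{proof}
By Lemma~\ref{smallcircles}, we can assume that all circles are essential. By Proposition~\ref{walls}, we can then assume that $A=U_A\cap\pi^{-1}(\alpha_A)$ for every lift. Keep the $U_A$ fixed. Any regular homotopy of the base curves during which the $\alpha_A$ stay embedded, and disjoint ones stay disjoint, induces an isotopy of the link.

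Let the base curves flow by curve shortening. Grayson's theorem applies to each $\alpha_A$, either in $\wt B$ or in the quotient of $\wt B$ by the stabilizer of $A$. A first contact between two disjoint curves $\alpha_A$, $\alpha_{A'}$ would take place in a compact set, modulo a common period if they have the same axis. It is thus excluded by the maximum principle.

Suppose that some base curves are inessential, and stop shortly before the first of them shrinks to a point. Among the curves which are about to vanish, choose one for which $\alpha_A$ bounds a disc $\Delta$ of least area. The disc $\Delta$ is small, so it embeds in $B$, and its interior contains no complete curve $\alpha_{A'}$. Every $\alpha_{A'}$ which meets $\Delta$ therefore meets $\alpha_A$. By Proposition~\ref{walls}(b), the solid torus $U_A\cap\pi^{-1}(\Delta)$ misses all other lifts. Its inward normal is nowhere vertical, so it induces the vertical framing. We omit this component by Lemma~\ref{trivial} and continue.

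Now all base curves are essential. After a long time, each $\alpha_A$ is the graph of a $C^1$-small periodic function over its axis. Deform this function linearly to its mean value. Disjoint graphs over the same axis remain disjoint. Graphs over different axes are disjoint if the axes are, and otherwise they cross once transversely, since the axes cover finitely many closed geodesics. At the end, graphs over the same axis are equal or disjoint. They cover finitely many primitive closed curves in $B$, and a small perturbation of these curves removes the triple points. This gives (T1).

For a sheet $P$ over $A$, let $V_P$ be the component of the preimage of $U_A$ which contains $P$. Since $A\subset U_A$ is a homotopy equivalence, $V_P$ contains no other sheet over $A$. Thus (T2) holds, and $V_P\cap V_Q=\emptyset$ in the situation of (T3).

Fix $Q$ and consider all sheets $P\neq Q$ whose base lines meet $\ell_Q$. Either $V_P$ misses the lifted collars which contain $V_Q$, or it lies in the same collars. In the second case, the two functions $z$ differ by one of finitely many nonzero constants, because there are only finitely many pairs of intersecting curves $\alpha_A$ up to deck transformations. Hence, over a compact subset of $\wt B$, these walls $V_P$ keep a positive distance from $V_Q$. The stabilizer of $Q$ acts cocompactly on $Q$, so (T3) holds if $N(L)$ is thin. Finally, (T4) can be arranged because $V_P$ and $\pi^{-1}(\ell_P)$ meet transversely.
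\end{proof}

\section{The complement of a taut link}\label{sec:complement}

Let $L$ be taut. We write $Y$ for the complement of the sheets in $\wt X$, and $\wt Y$ for its universal cover. This is also the universal cover of the interior of $X\setminus L$.

\subsection{Pages}

A \emph{page} over a base line $\ell$ is a component of $\pi^{-1}(\ell)\cap Y$. Let $Y_\ell\supset Y$ be the complement in $\wt X$ of those sheets whose base lines cross $\ell$ transversely.

\begin{prop}\label{pages}
The manifold $Y$ is aspherical, and every page over $\ell$ is $\pi_1$-injective in $Y_\ell$.
\end{prop}

\begin{proof}
Let $D\subset\wt B$ be a closed disc whose boundary is in general position to the base lines. The components of their intersections with $D$ are \emph{chords}. For a set $\Ch$ of chords, let $Y(D,\Ch)$ be obtained from $\pi^{-1}(D)$ by removing, for every chord in $\Ch$, the parts over this chord of the sheets whose base line contains it. For $\gamma\in\Ch$, let $\Ch_\gamma\subset\Ch$ be the set of chords which cross $\gamma$. Every compact subset of $\wt B$ lies in such a disc. It therefore suffices to show that $Y(D,\Ch)$ is aspherical and that each component $H$ of $\pi^{-1}(\gamma)\cap Y(D,\Ch)$ is $\pi_1$-injective in $Y(D,\Ch_\gamma)$.

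We first identify $D$ with a square in which $\gamma$ is vertical and every chord in $\Ch_\gamma$ is a graph from the left side to the right side. This is the usual sweeping argument for pseudolines. Consider one side of $\gamma$, and suppose that two chords of $\Ch_\gamma$ cross there. Among the pairs $(\beta,\beta')$ such that $\beta'$ is the first chord which $\beta$ meets after leaving $\gamma$, choose one whose intersection points with $\gamma$ are closest. The chords $\beta$, $\beta'$ and $\gamma$ bound a triangle.

No chord crosses the side of this triangle on $\beta$. If chords crossed the side on $\beta'$, the first of them would have to leave the triangle through $\gamma$, and it would form a closer pair with $\beta'$. So the triangle is empty, and we can push $\gamma$ across it. Repeating this on both sides of $\gamma$ until no crossing is left, we sweep out $D$ by arcs which meet each chord of $\Ch_\gamma$ once. These are the vertical segments of the square.

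In $\wh X$, the horizontal coordinate of the square is a proper submersion on $\pi^{-1}(D)$. It is also a submersion on the annuli over the chords of $\Ch_\gamma$. By Ehresmann's theorem, $Y(D,\Ch_\gamma)$ is the product of an interval with the slice
\[
 Z=\pi^{-1}(\gamma)\cap Y(D,\Ch_\gamma).
\]
Cutting $Z$ along the sheets over $\gamma$, which are simply-connected strips, gives the components $H$. So these are $\pi_1$-injective in $Z$, and hence in $Y(D,\Ch_\gamma)$.

Each $H$ is homotopy equivalent to a graph. Indeed, in every fibre we remove a locally finite family of disjoint lines from a plane. Cutting $H$ along the fibres over the crossing points of $\gamma$ thus gives contractible pieces which are glued along contractible sets.

Now $\gamma$ divides $D$ into two discs with fewer chords. Up to homotopy, $Y(D,\Ch)$ is obtained by gluing the two corresponding spaces along the aspherical, $\pi_1$-injective subspaces $H$. A graph of aspherical spaces with $\pi_1$-injective edge spaces is aspherical \cite{SW}. The assertion follows by induction on the number of chords.
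\end{proof}

\subsection{Books}

A \emph{tube} over a sheet $P$ is a component $\tau$ of the preimage of $N_P\setminus P$ in $\wt Y$. The meridian of $P$ generates $H_1(\wt X\setminus P)\cong\Zz$. Hence tubes are simply-connected, and $\theta$ lifts to a function $\tau\to\Rr$. In particular, each $\partial N(T)$ is $\pi_1$-injective in $X\setminus L$.

The \emph{book} $\Bk(\tau)$ is the union of $\tau$ and of all components of the preimage of $V_P\cap Y$ which meet $\tau$. It is closed and connected. The components of $\wt Y\setminus\Bk(\tau)$ are the \emph{sectors} of $\tau$. The group $\pi_1(X\setminus L)$ permutes tubes, books and sectors.

For $j\in\Zz$, the strip $\{|\theta-j\pi|<\pi/2\}$ in $\partial\tau$ is adjacent to one sector, which we denote by $K_j(\tau)$.

\begin{lemma}\label{sectors}
The sectors $K_j(\tau)$, $j\in\Zz$, are pairwise different.
\end{lemma}

\begin{proof}
Suppose that a component of the preimage of $V_P\cap Y$ meets $\tau$ at two angles. Then a path in $V_P\setminus P$ and a path in $N_P\setminus P$ between these angles form a loop which is null-homotopic in $Y$. The first path stays in one of the two contractible halves of $V_P\setminus P$. So the angles differ by $2\pi k$, where $k$ is the class of the loop in $H_1(\wt X\setminus P)$. Thus $k=0$.

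The component which meets $\tau$ at the angle $j\pi+\pi/2$ is a properly embedded, two-sided hypersurface in the simply-connected manifold $\wt Y$. It therefore separates, and by the previous paragraph it separates the strips of index $\leq j$ from those of index $>j$.
\end{proof}

By (T3), tubes over different sheets with intersecting base lines have disjoint books. We need one more case.

\begin{lemma}\label{disjointbooks}
Let $\tau$ be a tube over $P$, and let $\tau'\neq\tau$ be a tube which is joined to $\tau$ by the lift of a path $h$ in a page $H$ over $\ell_P$. Then $\Bk(\tau)$ and $\Bk(\tau')$ are disjoint.
\end{lemma}

\begin{proof}
Let $\tau'$ lie over $Q$. By (T4), $\ell_Q$ meets $\ell=\ell_P$, so (T3) settles the case $Q\neq P$. Let $Q=P$, and suppose that the books meet. Then $\tau$ and $\tau'$ are also joined by the lift of a path in $V_P$. Consequently $h$ is homotopic in $Y$, relative to its end points, to a path in $V_P\cup N_P$.

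The set $V_P\cup N_P$ is simply-connected, and it lies in $Y_\ell$ by (T3). Since $P$ separates $\pi^{-1}(\ell)$, the set $H\cap N_P$ is connected. So $h$ is homotopic in $Y_\ell$ to a path in $H\cap N_P$. By Proposition~\ref{pages}, the two paths are already homotopic in $H$. The lift of $h$ then ends in $\tau$, a contradiction.
\end{proof}

We write $K^c$ for $\wt Y\setminus K$.

\begin{lemma}\label{nesting}
Let $K$ and $K'$ be sectors of tubes with disjoint books $\Bk$ and $\Bk'$.
\begin{itemize}
\item[\textup{(a)}] If $\Bk'\subset K$, then $K^c$ lies in the component of $\wt Y\setminus\Bk'$ which contains $\Bk$.
\item[\textup{(b)}] If $K\cap K'\neq\emptyset$, then $K\subsetneq K'$ or $K'\subsetneq K$ or $K\cup K'=\wt Y$.
\end{itemize}
\end{lemma}

\begin{proof}
The closure of every sector meets its book, so $K^c$ is connected. This gives (a). For (b), suppose first that $\Bk'\not\subset K$. Then the connected set $K$ misses $\Bk'$, and hence $K\subset K'$. The inclusion is strict because the frontiers of $K$ and $K'$ are nonempty and lie in disjoint books. The case $\Bk\not\subset K'$ is symmetric. In the remaining case, (a) gives $K^c\subset K'$.
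\end{proof}

\section{Winding numbers of surfaces in the exterior}\label{sec:winding}

Let $L$ be taut, and let $E$ be the closure of $X\setminus N(L)$. We consider maps $f\colon S\to E$ of a compact, connected, oriented surface whose boundary curves are of two kinds. The \emph{peripheral} curves are mapped into $\partial N(L)$. The images of the \emph{free} curves project to the complement of the base curves in $B$.

\begin{thm}\label{winding}
Let $p_1,\ldots,p_n$ be the winding numbers of the peripheral curves. Suppose that they are not all zero and that
\[
 |p_1|+\cdots+|p_n|>-\chi(S).
\]
Then $S$ contains a properly embedded arc between two different peripheral curves whose image is homotopic in $E$, relative to its end points, into $\partial N(L)$.
\end{thm}

We assume that there is no such arc and derive the opposite inequality. The pages give $2|p_i|$ arcs which start on the $i$-th peripheral curve, and each arc runs inside a sector. The arcs may cross each other and themselves. Where two of them cross, we use Lemma~\ref{nesting} to decide which one continues. This produces a graph with at least two flat corners at each crossing. Along a path with flat corners the sectors are nested, and therefore every complementary disc has at least two corners which are not flat. The Euler characteristic then gives the inequality.

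\minisec{Rays}

Homotope $f$ so that $\theta$ has nonzero derivative along each peripheral curve with $p_i\neq0$ and is constantly $\pi/2$ on the others. We also arrange that the rest of $S$ is mapped to the interior of $E$ and that $f$ is in general position. The preimage of the base curves under $\pi\circ f$ then consists of immersed arcs and circles with transverse double points in the interior of $S$. The arcs end on peripheral curves.

A point of a peripheral curve with $\theta\in\pi\Zz$ is a \emph{prong}. The $i$-th peripheral curve has $2|p_i|$ prongs, and one arc starts at each of them. We discard the circles and all arcs which do not start at a prong.

Fix a lift of $f$ from the universal cover of $S$ to $\wt Y$. Consider a lifted arc which starts at a prong on a tube $\tau$ over $P$, at the angle $j\pi$. It projects to a page over $\ell_P$, and this page misses $V_P$ by (T2). So the interior of the arc lies in $K_j(\tau)$. We call this the \emph{sector of the arc}. There are two cases.

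\emph{The arc ends on a tube $\tau'\neq\tau$.} We direct it away from its prong and call it an \emph{ordinary ray}. By Lemma~\ref{disjointbooks}, the book $\Bk(\tau')$ lies in its sector. If the other end is also a prong, we replace the arc by two close parallel copies with opposite directions. Each copy is an ordinary ray with its own sector.

\emph{The arc ends on $\tau$.} We call it a \emph{returning ray}. By Lemma~\ref{sectors}, it ends at a prong with the same angle $j\pi$, so both ends give the same sector. The oriented boundary of $S$ crosses the arc in opposite directions at its two ends. Hence the peripheral curves at the ends have winding numbers of opposite signs, and in particular they are different. Since the lift of the arc returns to $\tau$, its image is homotopic into $\partial N(L)$. By our assumption, \emph{no returning ray is embedded in $S$}.

Consider a crossing of rays, and let $K_1$ and $K_2$ be the sectors of the two branches through a lift of this point. The two base lines cross, so the books are disjoint by (T3). Both sectors contain the image of the crossing. By Lemma~\ref{nesting}(b), either one sector is strictly contained in the other, or $K_1\cup K_2=\wt Y$. If $K_2\subsetneq K_1$, we call the passage of the first branch through the crossing an \emph{exit}. By equivariance, this does not depend on the lift.

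\minisec{The graph}

We construct a graph $\Gamma\subset S$ as a union of paths along the rays, one path from each prong. A crossing is \emph{visited} as soon as a path has reached it. On each returning ray we choose one passage through a crossing, the \emph{sink}, and we direct the ray from both ends towards its sink.

If a returning ray has an exit, we choose an exit as its sink. The returning rays without exits are then treated one after the other. We start a path at one end of such a ray and follow the ray until we reach a crossing which was visited before. This happens because the ray is not embedded. The path stops there, and this passage is the sink.

Now we start a path at each remaining prong in turn. It follows the directions of the rays and obeys these rules:
\begin{itemize}
\item It stops when it reaches $\partial S$ or a crossing which was visited before.
\item At any other crossing, it turns onto the other branch if its passage is an exit. Otherwise it goes straight on.
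\end{itemize}
The rules can always be carried out, since a sink is either an exit or lies at a visited crossing. Every crossing is left at most once, so no edge is used twice and the process ends.

Let $\Gamma$ be the union of all paths. It has the following properties.
\begin{itemize}
\item[(G1)] An edge of $\Gamma$ leaves every prong. All edges which arrive at $\partial S$ lie on ordinary rays.
\item[(G2)] At a crossing in $\Gamma$, exactly one half-edge is outgoing and at least one is incoming. Let $K_2$ be the sector of the branch with the outgoing half-edge and $K_1$ the sector of the other branch. Then either $K_2\subsetneq K_1$, or $K_1\cup K_2=\wt Y$ and the branch with sector $K_2$ also has an incoming half-edge in $\Gamma$.
\end{itemize}

Let $\wh S$ be the surface obtained by collapsing each peripheral curve to a point. We regard $\Gamma$ as a graph in $\wh S$ whose vertices are the visited crossings and the $n$ new points.

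\minisec{Corners}

Let $e$ be a half-edge of the lift of $\Gamma$ to the universal cover of $S$, on a ray with sector $K$. Put
\[
 O(e)=\begin{cases}K&\text{if $e$ is outgoing,}\\ K^c&\text{if $e$ is incoming.}\end{cases}
\]
The two halves of an edge have complementary sets. A corner of $\Gamma$ lifts to a pair $e,e'$ of half-edges which are consecutive at a crossing or along a lifted peripheral curve. We call the corner \emph{flat} if $O(e)\cap O(e')=\emptyset$, and \emph{sharp} otherwise.

\begin{lemma}\label{corners}
Every crossing in $\Gamma$ has at least two flat corners, and the $i$-th peripheral vertex has at least $2|p_i|$. A corner satisfies $O(e)\cup O(e')=\wt Y$ only if $e$ and $e'$ are the incoming and the outgoing half-edge of one branch at a crossing.
\end{lemma}

\begin{proof}
Consider a crossing, with the notation of (G2). If $K_2\subsetneq K_1$, the set $K_2$ of the outgoing half-edge is disjoint from $K_1^c$ and $K_2^c$. So both corners next to this half-edge are flat. If $K_1\cup K_2=\wt Y$, there is an incoming half-edge with the set $K_2^c$. This set is disjoint from $K_1^c$ and $K_2$, so both corners next to that half-edge are flat. The sets of two incoming half-edges both miss the image of the crossing. Moreover, $K_1^c\cup K_2\neq\wt Y$, since $K_1\not\subset K_2$ in both cases. This proves the assertions for crossings.

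Consider a lifted peripheral curve on a tube $\tau$. For every half-edge $e$ on it, $O(e)$ lies in a single sector of $\tau$. This is clear for outgoing half-edges, and for incoming ones it follows from (G1) and Lemma~\ref{nesting}(a). So all these sets miss $\Bk(\tau)$. Consecutive prongs have different sectors by Lemma~\ref{sectors}. Between them there is thus a corner whose two sets lie in different sectors, and this corner is flat.
\end{proof}

\begin{lemma}\label{faces}
Every component of $\wh S\setminus\Gamma$ which is an open disc has at least two sharp corners.
\end{lemma}

\begin{proof}
The graph has at least one edge because some $p_i$ is nonzero, so the boundary of the disc is a nonempty closed edge path. Lift the corresponding component of $S\setminus\Gamma$ to the universal cover of $S$. Let the $k$-th edge of its boundary begin with the half-edge $e_k$ and end with $\bar e_k$, for $k=1,\ldots,m$. Since $O(\bar e_k)=O(e_k)^c$, the corner between $\bar e_k$ and $e_{k+1}$ is flat if and only if $O(e_{k+1})\subset O(e_k)$.

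Suppose that all corners are flat, except possibly the one between $\bar e_m$ and $e_1$. Then $O(e_m)\subset O(e_1)$, that is, $O(\bar e_m)\cup O(e_1)=\wt Y$. By Lemma~\ref{corners}, the boundary goes straight along a ray at this corner. In particular, this corner is flat as well. The same argument now applies to every corner. So the boundary follows a single ray and closes up, which is impossible because rays are arcs.
\end{proof}

\minisec{The Euler characteristic}

Let $\flat(v)$ be the number of flat corners at a vertex $v$, and let $\sharp(C)$ be the number of sharp corners of a component $C$ of $\wh S\setminus\Gamma$. There are twice as many corners as edges, so
\[
 \chi(S)+n=\chi(\wh S)=\sum_v\Bigl(1-\frac{\flat(v)}2\Bigr)+\sum_C\Bigl(\chi(C)-\frac{\sharp(C)}2\Bigr).
\]
A component $C$ which is not an open disc has $\chi(C)\leq0$. This includes those which contain a free boundary curve. Together with Lemma~\ref{faces}, this shows that the second sum is at most zero. By Lemma~\ref{corners}, the first sum is at most $\sum_i(1-|p_i|)$. Hence $\sum_i|p_i|\leq-\chi(S)$, which proves Theorem~\ref{winding}.\qed

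\section{Asphericity of the surgered manifolds}\label{sec:aspherical}

In this section, we prove Theorems~\ref{thm:A} and~\ref{thm:B}. By Proposition~\ref{taut}, it suffices to prove the conclusions of Theorem~\ref{thm:B} for a taut link $L$. Write $X'=E\cup N'$, where $N'$ is a union of copies of $T^2\times D^2$ which are attached with slopes of nonzero winding number. The exterior $E$ is aspherical by Proposition~\ref{pages}.

\begin{lemma}\label{pi2}
We have $\pi_2(X')=0$.
\end{lemma}

\begin{proof}
By transversality to the cores, a map $S^2\to X'$ is homotopic to one which takes disjoint discs $D_1,\ldots,D_n$ into $N'$ and the remaining planar surface $S$ into $E$. Choose such a representative with $n$ minimal.

The curve $\partial D_i$ represents a multiple of a surgery slope. This multiple is nonzero, since otherwise $D_i$ could be homotoped into $\partial N'$ by the asphericity of $N'$. Hence all winding numbers $p_i$ are nonzero. If $n\geq1$, then $\sum|p_i|\geq n>n-2=-\chi(S)$. Theorem~\ref{winding} gives an embedded arc between two different discs which can be homotoped into $\partial N'$. After this homotopy, the two discs and a thin band along the arc form a single disc which is mapped into $N'$. This contradicts minimality. So $n=0$, and the map is null-homotopic in $E$.
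\end{proof}

\begin{lemma}\label{injective}
Let $M$ be a component of $N'$, a component of $\partial X'$ or a fibre of $X$ which misses $L$. Then $M$ is $\pi_1$-injective in $X'$.
\end{lemma}

\begin{proof}
In the last case, choose $N(L)$ so thin that it misses $M$. In all cases $M\cap E$ is $\pi_1$-injective in $E$: fibres and components of $\partial X$ are even $\pi_1$-injective in $X$, and the components of $\partial N(L)$ were treated in Section~\ref{sec:complement}.

Suppose that a loop $\delta$ in $M\cap E$ is essential in $M$ but bounds a disc in $X'$. Arrange the disc as in the previous proof, and choose $\delta$ and the disc so that $n$ is minimal. Then $n\geq1$, and the winding numbers of the curves $\partial D_i$ are nonzero. The loop $\delta$ is a peripheral or a free boundary curve of $S$, and $-\chi(S)=n-1$. So Theorem~\ref{winding} applies.

An arc between two discs reduces $n$ as before. If the arc joins $\delta$ to a disc $D_i$, then $M$ is the component of $N'$ which contains the image of $D_i$. Homotope a band along the arc into $\partial M$, and remove the band and $D_i$ from the disc. The new boundary loop is homotopic to $\delta$ in $M$, and $n$ has decreased. Both cases contradict minimality.
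\end{proof}

\begin{lemma}\label{ends}
The group $G=\pi_1(X')$ has one end.
\end{lemma}

\begin{proof}
The group is infinite by Lemma~\ref{injective}. By Stallings's theorem \cite{SW}, it suffices to show that $G$ fixes a vertex whenever it acts on a tree without inversions and with finite edge stabilizers. We identify $X\setminus L$ with $E\setminus\partial N(L)$. Its preimage $E'$ in the universal cover of $X'$ is connected.

For $x\in X\setminus L$, remove $L$ from the fibre through $x$, and let $\Phi_x$ be the component of $x$. This is the whole fibre or an open subsurface which is bounded by essential curves. A compact core of $\Phi_x$ can be pushed into a nearby fibre which misses $L$. Let $\wt x\in E'$ lie over $x$, and let $G_{\wt x}\subset G$ be the corresponding image of $\pi_1(\Phi_x,x)$. By Lemma~\ref{injective}, it is an infinite subgroup of a closed surface group in $G$.

The surface group has one end, so it fixes a vertex. Hence $G_{\wt x}$ fixes a vertex $v(\wt x)$, which is unique because edge stabilizers are finite. An essential loop in $\Phi_x$ can be pushed into all nearby fibres without meeting $L$. Thus $G_{\wt x}\cap G_{\wt y}$ is infinite for $\wt y$ near $\wt x$, and $v$ is locally constant. So $v$ is constant. Since it is also equivariant, its value is fixed by $G$.
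\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
In view of Lemma~\ref{injective}, it remains to show that the universal cover $\wt X'$ is contractible. We have $H_2(\wt X')=0$ by Lemma~\ref{pi2}, and $H_4(\wt X')=0$ because $\wt X'$ is noncompact. By Poincaré duality, $H_3(\wt X')$ is the middle term of the exact sequence
\[
 H^0_c(\partial\wt X')\to H^1_c(\wt X',\partial\wt X')\to H^1_c(\wt X').
\]
The first term vanishes because all boundary components of $\wt X'$ are noncompact by Lemma~\ref{injective}. The last term is $H^1(G;\Zz G)$, which vanishes by Lemma~\ref{ends}. Thus $\wt X'$ is acyclic and simply-connected, and hence contractible.
\end{proof}

Gluing along aspherical, $\pi_1$-injective boundary components preserves asphericity \cite{SW}. This gives the following consequence, which includes fibre sums along components of bi-Lagrangian links.

\begin{cor}\label{gluing}
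Let a connected manifold be glued from finitely many manifolds $X'$ as in Theorem~\ref{thm:B} by arbitrary diffeomorphisms between boundary components. Then it is aspherical, and every piece is $\pi_1$-injective in it.\qed
\end{cor}

\begin{rem}
Multiplicity zero has to be excluded in Theorem~\ref{thm:B}. Take $X=B\times F$ with $B$ closed and $T=\alpha\times c$ with nonseparating simple curves $\alpha$ and $c$. Let the slope be the push-off of $\alpha$. Choose curves $c',d'\subset F\setminus c$ which meet once, and a curve $\beta\subset B$ which meets $\alpha$ once. After the surgery, the fundamental group of the torus $\alpha\times c'$ has cyclic image. In an aspherical manifold, such a torus would be null-homologous, but this one meets $\beta\times d'$ once.
\end{rem}

\section{The manifolds of Lidman and Piccirillo}\label{sec:LP}

We recall the construction from \cite[Section 1]{LP}. Let $F$ have genus two, and let $a,b,c,d,e$ be a chain of five curves in $F$. Let $\phi$ be an orientation-preserving involution which exchanges $a$ with $e$ and $b$ with $d$, and which preserves $c$ with its orientation. Let $\psi$ be the product of the Dehn twists along $a$ and $b$, so that $\psi$ fixes $e$. The base $B$ is a one-holed torus with simple curves $\alpha$ and $\beta$ which meet once. The bundle $X\to B$ has monodromy $\phi$ along $\alpha$ and $\psi$ along $\beta$.

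The curve $c$ sweeps out a torus $T_\alpha$ over $\alpha$, and $e$ sweeps out a torus $T_\beta$ over $\beta$. These tori are disjoint. The manifold $V$ is the result of a Luttinger surgery on each of them, in directions which project to $\alpha$ and $\beta$. Lidman and Piccirillo show that $V$ is spin and has the homology of $S^2$. They obtain a cohomology $S^2\times S^2$ and a cohomology $\CP^2\#\overline{\CP}{}^2$ by gluing two copies of $V$ in two ways. The first of these is a double cover of their rational homology sphere $W$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $\phi$ and $\psi$ so that they preserve an area form on $F$. This form induces a closed 2-form $\Omega$ on the flat bundle $X$. Both $\Omega$ and $\pi^*\sigma$ vanish on $T_\alpha$ and $T_\beta$. The tori are $\pi_1$-injective since $\alpha$, $\beta$, $c$ and $e$ are essential. By Theorem~\ref{thm:B}, the manifold $V$ is aspherical and $\partial V$ is $\pi_1$-injective, whatever the directions of the surgeries are. By Corollary~\ref{gluing}, every union of two copies of $V$ along their boundaries is aspherical, and hence so is $W$.

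The double of $V$ has an orientation-reversing reflection. It is symplectic, since it is obtained by four Luttinger surgeries on the doubled flat bundle. It is spin, its first homology vanishes and its Euler characteristic is 4. So it has the cohomology ring of $S^2\times S^2$.
\end{proof}

In particular, the genus-two surface group in $\pi_1(\partial V)$ embeds in $\pi_1(V)$. This solves the problem which is left open in \cite[Theorem 1.3]{Wuebben}: the separating curve of the fibre has infinite order in $\pi_1(V)$, and no gluing of two copies of $V$ is homeomorphic to $S^2\times S^2$ or $\CP^2\#\overline{\CP}{}^2$.

\end{document}
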